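\documentclass[a4paper]{amsart}
\usepackage[textwidth=15cm,top=3cm,bottom=3cm,hcentering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ob}{\mathrm{Ob}}

\title{On the Chern classes of rank two bundles over projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

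\begin{abstract}
We determine, for every $n$, which pairs of integers are the Chern classes of a topological complex vector bundle of rank two over $\CP^n$. Schwarzenberger's integrality conditions are sufficient except when $n=5$. The proof combines Galois weights with a factorization of the Frobenius map of projective space. It also establishes the Feder--Gitler conjecture on self-maps of $\HP^n$ at all odd primes, and hence for all odd degrees.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Deciding which integers occur as Chern classes of a vector bundle of small rank over $\CP^n$ is a classical problem, and the first non-trivial rank is two. Write the total Chern class of such a bundle as
\[1+c_1x+c_2x^2=(1+\alpha x)(1+\beta x).\]
Its Chern character $e^{\alpha x}+e^{\beta x}$ comes from $K$-theory, which gives the \textit{Schwarzenberger conditions} \cite{Sch}:
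\begin{equation}\tag{$S_n$}
\binom{\alpha}{j}+\binom{\beta}{j}\in\ZZ\qquad\text{for }1\leq j\leq n.
\end{equation}
The question is whether topology imposes anything else. Much of its interest comes from Hartshorne's conjecture that algebraic bundles of rank two split for $n\geq 7$ \cite{Ha}, since a new topological condition would exclude possible counterexamples.

The answer is known in low dimensions. Atiyah and Rees \cite{AR} treated $n=3,4$. Switzer \cite{Sw} treated $n=5,6$ and found an additional condition for $n=5$ (see also \cite[I.6]{OSS}). In higher dimensions, Rees \cite{Re} and Smith \cite{Sm} constructed non-split examples. The recent enumerations of bundles in \cite{Hu}, \cite{CHO} and \cite{Op} concern the metastable range or fixed small dimensions, so they do not reach rank two when $n$ is large. To our knowledge, the problem was open in general for $n\geq 7$. The difficulty is that the obstructions lie in the groups $\pi_{2j-2}(S^3)$, which are unknown for large $j$.

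In this work we solve the problem in all dimensions, without computing these groups. Let $D=c_1^2-4c_2$ and let $\ell$ be a prime. If $D$ is a square in $\QQ_\ell$, set $F_\ell(D)=\infty$. Otherwise write $D=\ell^{2a}D_0$, where $D_0$ is a discriminant of the ring of integers of $\QQ_\ell(\sqrt D)$, and set
\[F_\ell(D)=\begin{cases}(\ell+1)\,\ell^a&\text{if $\QQ_\ell(\sqrt D)$ is unramified,}\\ 2\,\ell^{a+1}&\text{if it is ramified.}\end{cases}\]
We prove:

\begin{thmintro}[Theorem \ref{theo:main}]
For $n\neq 5$ and integers $c_1,c_2$, the following are equivalent:
\begin{enumerate}
\item There is a topological rank two bundle over $\CP^n$ with Chern classes $c_1x$ and $c_2x^2$.
\item The Schwarzenberger conditions $(S_n)$ hold.
\item $n<F_\ell(D)$ for every prime $\ell$.
\end{enumerate}
For $n=5$ the same is true after adding the condition $D\not\equiv 20\pmod{32}$ to $(2)$ and $(3)$.
\end{thmintro}

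Thus Switzer's condition is the only exception, and no further topological restriction on Chern classes is available in the range of Hartshorne's conjecture.

There is a parallel problem over the quaternions. Feder and Gitler \cite{FG} showed that if $k$ is the degree on $H^4$ of a self-map of $\HP^n$, then for $1\leq m\leq n$ we have
\begin{equation}\tag{$C_m$}
\prod_{i=0}^{m-1}(k-i^2)\equiv 0\quad\text{modulo }\begin{cases}(2m)!&\text{if $m$ is even,}\\ (2m)!/2&\text{if $m$ is odd,}\end{cases}
\end{equation}
and they conjectured the converse. It is known for $n\leq 5$ and in a stable form (see \cite{McG}, \cite{GS} and \cite{Gr}). We prove:

\begin{thmintro}[Theorem \ref{theo:quat}]
If $k$ satisfies $(C_1),\dots,(C_n)$, then $\HP^n$ has a self-map of degree $k$ after completion at any odd prime. If moreover $k$ is odd, then $\HP^n$ itself has a self-map of degree $k$.
\end{thmintro}

Let us outline the method. The starting point is the use of weights with $\ell$-adic coefficients by Cirici and Horel \cite{CH}. They show that pieces of different Frobenius weights cannot interact unless the weights are congruent modulo a divisor of $\ell-1$, and they deduce splittings of homotopy types in a tame range. We apply this principle to the Postnikov tower of $BSU(2)$, using Sullivan's Galois action \cite{Su}. The cell of dimension $2j$ in $\CP^\infty$ has weight $j$, while all homotopy groups of $BSU(2)$ have weight $2$. So only one cell in every $\ell-1$ can carry an obstruction.

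The tame range ends at the first such cell. To go further we use the Frobenius map $[z_i]\mapsto[z_i^\ell]$ at the prime $\ell$ itself. We factor it through weighted projective spaces, raising one coordinate at a time. By Selick's exponent theorem \cite{Se}, each factor kills one of the remaining obstructions. A solution defined below the $M$-th cell can use $M$ factors, so it is carried to a solution defined below the cell $M+M(\ell-1)=\ell M$. This is exactly the rate at which $F_\ell$ grows.

For $\ell=2$ the weights give no information, and we count stages of the unstable Adams tower instead. The idea of playing homologically trivial maps against a vanishing line is borrowed from the work of Kreck and Traving on complete intersections \cite[Section 8]{Kr}.

\subsection*{Perspectives}
We do not settle the Feder--Gitler conjecture for even degrees. What remains is its $2$-primary part, where our argument fails because $\HP^\infty$ has no self-map of degree $4$. We also do not count the bundles with given Chern classes. The same factorization of Frobenius should be useful in rank $r>2$, at least at primes larger than $r$.

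\subsection*{Organization of the paper}
Section \ref{sec:int} reduces the problem to one prime at a time and derives the necessary conditions. Section \ref{sec:frob} contains the construction of $\ell$-adic bundles, in Theorem \ref{theo:odd} for odd primes and in Theorem \ref{theo:two} for the prime two. Section \ref{sec:main} assembles the main results and gives examples.

\section{Integrality of Chern classes}\label{sec:int}

Throughout, $\ell$ is a prime and $v$ is the $\ell$-adic valuation. We denote by $L$ the Hopf bundle and by $x$ its first Chern class, and we set $y=L-1$ and $z=L+L^{-1}-2$.

\subsection{Rationale}
Rationally, $BU(2)$ is a product of Eilenberg--MacLane spaces and any Chern classes can be realized. The problem is therefore local.

\begin{definition}
A pair $(c_1,c_2)\in\ZZ_\ell^2$ is \textit{$\ell$-realizable} on $\CP^n$ if there is a map $\CP^n\to BU(2)^\wedge_\ell$ with Chern classes $c_1x$ and $c_2x^2$. An element $k\in\ZZ_\ell$ is \textit{$\ell$-realizable} on $\HP^n$ if there is a map $\HP^n\to BSU(2)^\wedge_\ell$ of degree $k$ on $H^4$.
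\end{definition}

\begin{lemma}\label{lemm:square}
A pair of integers which is $\ell$-realizable on $\CP^n$ for all $\ell$ is realized by a rank two bundle. An integer which is $\ell$-realizable on $\HP^n$ for all $\ell$ is the degree of a self-map of $\HP^n$.
\end{lemma}

\begin{proof}
Let $G$ be $U(2)$ or $SU(2)$. By the arithmetic square \cite{Su}, $BG$ is the homotopy pullback of
\[BG_\QQ\longrightarrow\Big(\prod_\ell BG^\wedge_\ell\Big)_\QQ\longleftarrow\prod_\ell BG^\wedge_\ell.\]
The Chern classes identify the middle space with a product of Eilenberg--MacLane spaces. So the given $\ell$-adic maps and the rational map with the same Chern classes become homotopic there, and they assemble to a map to $BG$. A map $\HP^n\to BSU(2)=\HP^\infty$ compresses into $\HP^n$ by cellular approximation.
\end{proof}

\subsection{Preliminaries on discriminants}\label{subsec:disc}
Let $(c_1,c_2)\in\ZZ_\ell^2$, with Chern roots $\alpha,\beta$ and discriminant $D=(\alpha-\beta)^2$. If $D$ is a square in $\QQ_\ell$, then $\alpha,\beta\in\ZZ_\ell$. In that case the pair is $\ell$-realizable on every $\CP^n$, by a map through the completed classifying space of the maximal torus.

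Tensor product gives an action of $K(\ZZ_\ell,2)$ on $BU(2)^\wedge_\ell$. Hence $\ell$-realizability is unchanged if we add the same $\gamma\in\ZZ_\ell$ to both roots. We call this \textit{twisting}. It preserves $D$. It also preserves the $\ell$-integrality of $(1+y)^\alpha+(1+y)^\beta$ modulo $y^{n+1}$, which is the $\ell$-primary part of $(S_n)$.

Suppose now that $D=\ell^{2a}D_0$ is not a square, with $D_0$ as in the introduction. Let $\Oo$ be the ring of integers of $\QQ_\ell(\sqrt D)$. Then $\ZZ_\ell[\alpha]=\ZZ_\ell+\ell^a\Oo$. After twisting we may therefore assume that
\begin{equation}\label{eq:normal}
\alpha=\ell^a\omega,\qquad\Oo=\ZZ_\ell[\omega],
\end{equation}
where $\omega$ is a uniformizer in the ramified case. For odd $\ell$ we have $a=\lfloor v(D)/2\rfloor$, and the extension is ramified exactly when $v(D)$ is odd. For $\ell=2$ we have $D_0\equiv 5\pmod 8$ in the unramified case and $D_0\equiv 8,12\pmod{16}$ in the ramified case.

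If $\ell$ is odd or $c_1$ is even, we may instead twist to the pair $(0,-k)$ with $k=D/4$. For $t^2=k$, the classical expansion of Chebyshev polynomials reads
\begin{equation}\label{eq:cheb}
(1+y)^t+(1+y)^{-t}=2+\sum_{m\geq 1}a_m(k)z^m,\qquad a_m(k)=\frac{2}{(2m)!}\prod_{i=0}^{m-1}(k-i^2).
\end{equation}
Since $z=y^2/(1+y)$, this series is $\ell$-integral modulo $y^{n+1}$ if and only if $a_m(k)\in\ZZ_\ell$ whenever $2m\leq n$.

\subsection{Necessary conditions}
The following computation is in the spirit of McGibbon's analysis of the congruences $(C_m)$ in \cite{McG}.

\begin{lemma}\label{lemm:am}
If $k\in\ZZ_\ell$ is not a square and $m=F_\ell(4k)/2$, then $v(a_m(k))=-1$.
\end{lemma}

\begin{proof}
Write $k=\ell^{2c}k_0$ with $v(k_0)\leq 1$. Then $m=\ell^cm_0$, where $m_0$ is given by the following table.
\[\begin{array}{l|l|c|c|c}
\ell&k_0&m_0&v\big(2\prod_{i<m_0}(k_0-i^2)\big)&v((2m_0)!)\\ \hline
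\text{odd}&\text{non-square unit}&(\ell+1)/2&0&1\\
\text{odd}&v(k_0)=1&\ell&1&2\\
2&k_0\equiv 2,3\bmod 4&2&2&3\\
2&k_0\equiv 5\bmod 8&3&3&4
\end{array}\]
In each case $v(a_{m_0}(k_0))=-1$. Now $v(k-i^2)=2v(i)$ if $v(i)<c$, and $v(k-i^2)=2c+v(k_0-i_0^2)$ if $i=\ell^ci_0$. Setting $e=\sum_{r=1}^c2m/\ell^r$, we obtain
\[\sum_{i<m}v(k-i^2)=e+\sum_{i_0<m_0}v(k_0-i_0^2).\]
Legendre's formula gives $v((2m)!)=e+v((2m_0)!)$. Hence $v(a_m(k))=v(a_{m_0}(k_0))$.
\end{proof}

\begin{proposition}\label{prop:necessary}
If $(c_1,c_2)\in\ZZ^2$ satisfies $(S_n)$, then $n<F_\ell(D)$ for every $\ell$.
\end{proposition}

\begin{proof}
If $\ell$ is odd or $c_1$ is even, this follows from \eqref{eq:cheb} and Lemma \ref{lemm:am}. Let $\ell=2$ and let $c_1$ be odd. If $c_2$ is even, then $D\equiv 1\pmod 8$ is a square. If $c_2$ is odd, then $F_2(D)=3$. In that case $6\big(\binom{\alpha}{3}+\binom{\beta}{3}\big)\equiv c_1c_2\pmod 2$ is odd, so $(S_3)$ fails.
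\end{proof}

The exceptional condition is due to Switzer \cite{Sw}. We include a short proof.

\begin{proposition}\label{prop:five}
No rank two bundle over $\CP^5$ has $D\equiv 20\pmod{32}$.
\end{proposition}

\begin{proof}
Such a bundle has $c_1$ even. After twisting it is an $SU(2)$-bundle $E$ with $c_2=-k$ and $k\equiv 5\pmod 8$. The number $a_2=k(k-1)/12$ is then an odd integer. By \cite{Fu}, the group $KSp(\CP^5)$ is torsion free and $KO(\CP^5)=\ZZ[z]/(2z^3,z^4)$.

The class $e=2+kz+a_2z^2$ is symplectic on $\CP^\infty$, as every power of $z$ has the form $V+\overline V$. Its restriction to $\CP^5$ has the same complexification as $E$, so it equals $E$ in $KSp(\CP^5)$. The second exterior power defines an operation $KSp\to KO$. In $KO(\CP^\infty)=\ZZ[[z]]$ we have $\Lambda^2e=(e^2-\psi^2e)/2$ with $\psi^2z=4z+z^2$. The coefficient of $z^3$ in $\Lambda^2e$ is therefore $(k-4)a_2$, which is odd. This contradicts the triviality of $\Lambda^2E$.
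\end{proof}

\section{Frobenius and weights in obstruction theory}\label{sec:frob}

The goal of this section is to show that the bound $F_\ell$ is attained. Passing from $a$ to $a+1$ in \eqref{eq:normal} amounts to pulling back along the Frobenius map of $\CP^\infty$. We begin by cutting this map into small steps.

\subsection{Weighted projective spaces}
For $0\leq q\leq\infty$, let $P_q=S^\infty/S^1$, where the circle acts with weight $\ell$ on the coordinates $z_i$ with $0\leq i<q$ and with weight $1$ on the others. Thus $P_0=P_\infty=\CP^\infty$. Raising a coordinate to the $\ell$-th power will mean applying $u\mapsto u^\ell/|u|^{\ell-1}$ to it. For finite $q$ we define
\[f_q:P_{q-1}\longrightarrow P_q\quad(q\geq 1),\qquad g_q:P_q\longrightarrow P_\infty\]
by raising, respectively, the coordinate $z_{q-1}$ and all coordinates $z_i$ with $i\geq q$. We have $g_qf_q=g_{q-1}$, so that
\[g_0=g_qf_qf_{q-1}\cdots f_1.\]
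The map $g_0$ is the Frobenius map, and $g_0^*x=\ell x$. Let $P_q^j\subset P_q$ be the subspace where $z_i=0$ for all $i>j$.

\begin{lemma}\label{lemm:cells}
The space $P_q$ is a CW complex with one cell in each even dimension and with $2j$-skeleton $P_q^j$. The maps $f_q$ and $g_q$ are cellular. The map $f_q$ has degree $\ell$ on the $2j$-cell for all $j\geq q$. In particular, it is zero on $H^{2j}(-;\FF_\ell)$ for $j\geq q$.
\end{lemma}

\begin{proof}
Consider the map $D^{2j}\to P_q^j$ sending $u=(z_0,\dots,z_{j-1})$ to the orbit of $(u,\sqrt{1-|u|^2})$. It is onto, and it sends the boundary to $P_q^{j-1}$. The weight of $z_j$ divides the weights of the earlier coordinates, so the stabilizer of a non-zero $z_j$ acts trivially on them. Hence the map is injective on the interior, and it is a characteristic map. For $j\geq q$, the map $f_q$ acts on $D^{2j}$ by raising one coordinate to the $\ell$-th power.
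\end{proof}

\subsection{Galois weights}
In this subsection and the next, $\ell$ is odd and $\mu\subset\ZZ_\ell^\times$ is the group of roots of unity of order dividing $\ell-1$. By an equivariant map we mean a map of Borel constructions over $B\mu$. We first construct the action of $\mu$ on the source.

\begin{lemma}\label{lemm:action}
Up to mod $\ell$ homology equivalence, the spaces $P_q$ carry actions of $\mu$ for which $f_q$ and $g_q$ are equivariant and $P_0=P_\infty$ as $\mu$-spaces. An element $\zeta\in\mu$ acts on $H^{2j}(P_q;\ZZ_\ell)$ by $\zeta^j$.
\end{lemma}

\begin{proof}
We use the presentation of toric varieties as homotopy colimits of tori (see \cite{WZZ}). The sphere $S^\infty$ is an infinite join of circles. It is thus the homotopy colimit of the tori $(S^1)^I$ along the projections, where $I$ runs over the non-empty finite sets of coordinates. Dividing by $S^1$ presents $P_q$ as the homotopy colimit of the tori $(S^1)^I/S^1$. The maps $f_q$ and $g_q$ are induced by homomorphisms of these diagrams, and the diagrams for $q=0$ and $q=\infty$ coincide.

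A torus with fundamental group $\Lambda$ is naturally equivalent to $B\Lambda$. Replace it by $B(\Lambda\otimes\ZZ_\ell)$. This does not change mod $\ell$ homology, and scalar multiplication gives the required actions.

The subspace $P_q^1$ becomes the suspension of $B\ZZ_\ell$, so $\zeta$ acts on $H^2$ by $\zeta$. The module $H^{2j}(P_q;\ZZ_\ell)$ is free of rank one and contains the non-zero class $(g_q^*x)^j$. So $\zeta$ acts on it by $\zeta^j$.
\end{proof}

For the target we use Sullivan's model \cite{Su}
\[B:=\big(K(\ZZ_\ell,2)_{h\{\pm1\}}\big)^\wedge_\ell\simeq BSU(2)^\wedge_\ell.\]
The group $\mu$ acts on $B$ through $\mu/\{\pm1\}$, and $\zeta$ has degree $\zeta^2$. We denote by $t_{\leq i}B$ the Postnikov truncations, so that $t_{\leq 4}B=K(\ZZ_\ell,4)$.

\begin{lemma}\label{lemm:target}
For $i>4$, the group $\pi_iB$ is an $\FF_\ell$-vector space on which $\zeta\in\mu$ acts by $\zeta^2$.
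\end{lemma}

\begin{proof}
Selick's theorem \cite{Se} states that, for odd $\ell$, the $\ell$-primary torsion of $\pi_*(S^3)$ is killed by $\ell$. This gives the first claim. The loop map of $\zeta$ is a self-map of $(S^3)^\wedge_\ell$ of degree $\zeta^2$. Since $S^3$ is a group, precomposition with $\theta\in\pi_{i-1}(S^3)^\wedge_\ell$ is a homomorphism from the group $\ZZ_\ell$ of self-maps to $\pi_{i-1}(S^3)^\wedge_\ell$. It sends $1$ to $\theta$ and kills $\ell\ZZ_\ell$, so it sends $\zeta^2$ to $\zeta^2\theta$.
\end{proof}

The next proposition is our version of the separation of weights in \cite[Section 4.1]{CH}.

\begin{proposition}\label{prop:weights}
Let $M\geq 3$ and let $h:P_q\to t_{\leq 2M-2}B$ be an equivariant map.
\begin{enumerate}
\item If $M\not\equiv 2\pmod{\ell-1}$, then $h$ lifts equivariantly to $t_{\leq 2M}B$.
\item If $1\leq q\leq M$, then $hf_q$ lifts equivariantly to $t_{\leq 2M}B$.
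\end{enumerate}
\end{proposition}

\begin{proof}
The order of $\mu$ is prime to $\ell$. So the obstruction to an equivariant lift to $t_{\leq 2M-1}B$ is an invariant class
\[o\in H^{2M}(P_q;\pi_{2M-1}B)^\mu,\]
which vanishes if and only if the ordinary obstruction does. The following obstruction lies in odd-degree cohomology and is zero.

By Lemmas \ref{lemm:action} and \ref{lemm:target}, invariance means that $(\zeta^M-\zeta^2)o=0$ for all $\zeta\in\mu$. This proves (1). The coefficients form an $\FF_\ell$-vector space, so $f_q^*o=0$ for $q\leq M$ by Lemma \ref{lemm:cells}. This proves (2).
\end{proof}

\subsection{Odd primes}
For $k\in\ZZ_\ell$, the class $-kx^2$ has weight $2$. It therefore defines an equivariant map $P_0\to t_{\leq 4}B$, where we identify $t_{\leq 4}B$ with $K(\ZZ_\ell,4)$ by means of $c_2$.

\begin{definition}
We say that $k$ has \textit{level $M$} if this map lifts equivariantly to $t_{\leq 2M-2}B$.
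\end{definition}

\begin{proposition}\label{prop:amplify}
If $k$ has level $M\geq 3$ and $M\equiv 2\pmod{\ell-1}$, then $\ell^2k$ has level $\ell M$.
\end{proposition}

\begin{proof}
Set $M_i=M+i(\ell-1)$. We construct equivariant maps
\[h_i:P_{M-i}\longrightarrow t_{\leq 2M_i-2}B,\qquad 0\leq i\leq M.\]
Let $h_0$ be the given lift, precomposed with $g_M$. Suppose that $h_i$ is defined and $i<M$. Since $1\leq M-i\leq M_i$, part (2) of Proposition \ref{prop:weights} lifts $h_if_{M-i}$ to $t_{\leq 2M_i}B$. None of the integers $M_i+1,\dots,M_{i+1}-1$ is congruent to $2$ modulo $\ell-1$. So part (1) lifts it further to $t_{\leq 2M_{i+1}-2}B$, and this defines $h_{i+1}$.

The last map $h_M$ is defined on $P_0$ and lifts the class $g_0^*(-kx^2)=-\ell^2kx^2$. Finally, $M_M=\ell M$.
\end{proof}

\begin{theorem}\label{theo:odd}
Let $\ell$ be odd and $k\in\ZZ_\ell$. Then $(0,-k)$ is $\ell$-realizable on $\CP^n$ for $n<F_\ell(4k)$, and $k$ is $\ell$-realizable on $\HP^n$ for $2n<F_\ell(4k)$.
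\end{theorem}

\begin{proof}
If $k=t^2$ with $t\in\ZZ_\ell$, multiplication by $t$ on $K(\ZZ_\ell,2)$ induces a self-map of $B$ of degree $k$, and both claims follow. Otherwise write $k=\ell^{2a}k_0$ with $v(k_0)\leq 1$.

By part (1) of Proposition \ref{prop:weights}, every element of $\ZZ_\ell$ has level $\ell+1$. If $v(k_0)=1$, then $k_0$ has level $2\ell$. Indeed, the first $\ell$-torsion in $\pi_*(S^3)$ is in degree $2\ell$, so $t_{\leq 2\ell}B=K(\ZZ_\ell,4)$. The obstruction for $M=\ell+1$ is thus pulled back from the reduced mod $\ell$ cohomology of $K(\ZZ_\ell,4)$. This cohomology is generated as an algebra by Steenrod operations on the fundamental class, whose pullback $-k_0x^2$ vanishes modulo $\ell$. So the obstruction is zero, and the next one occurs at $M=2\ell$.

Both $\ell+1$ and $2\ell$ are congruent to $2$ modulo $\ell-1$, and so are their multiples by powers of $\ell$. Applying Proposition \ref{prop:amplify} $a$ times, we find that $k$ has level $F=F_\ell(4k)$.

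The subgroup $\{\pm 1\}$ acts trivially on $B$, so the resulting map factors through $(P_0)_{h\{\pm1\}}$. The class $x$ gives an equivariant mod $\ell$ equivalence $P_0\to K(\ZZ_\ell,2)$, so the $\ell$-completion of this homotopy quotient is $B$. We obtain a map $\HP^\infty\to t_{\leq 2F-2}B$ of degree $k$. Its pullback to any complex of dimension at most $2F-2$ lifts to $B$. Apply this to $\HP^n$ and to $\CP^n\to\HP^\infty$.
\end{proof}

\subsection{The unstable Adams tower}
For the rest of this section $\ell=2$, and cohomology is taken with coefficients in $\FF_2$. Let $Y=BU(2)^\wedge_2$, let $R^\bullet Y$ be its Bousfield--Kan resolution \cite{BK} and let $Y_s=\mathrm{Tot}_sR^\bullet Y$. Then $Y\simeq\mathrm{holim}\,Y_s$. The space $Y_0$ is a product of mod $2$ Eilenberg--MacLane spaces. Each map $Y_s\to Y_{s-1}$ is a principal fibration, classified by a map to another such product $K_s$.

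Let $(X,A)$ be a CW pair with a fixed map $A\to Y$. An \textit{$s$-stage} is a map $X\to Y_s$ extending $A\to Y_s$. We call it \textit{reduced} if its projection to $Y_0$ is null-homotopic, that is, if the associated homomorphism $\tilde H^*(Y)\to\tilde H^*(X)$ is zero. An $(s-1)$-stage lifts to an $s$-stage if and only if a natural obstruction
\[o\in C^s(X,A):=[X/A,K_s]\]
vanishes. This group is a product of copies of the groups $H^i(X,A)$.

We use two standard facts about a reduced $(s-1)$-stage with $s\geq 3$. The first is Bousfield's obstruction theory \cite{Bo}.

\begin{itemize}
\item[(B)] The group $C^s(X,A)$ is the term of degree $s$ in the normalized cochain complex of the cosimplicial group $\pi_{s-1}\mathrm{Map}_*(X/A,R^\bullet Y)$, and $o$ is a cocycle. Any coboundary can be added to $o$ by changing the $(s-1)$-stage while keeping the underlying $(s-2)$-stage.
\end{itemize}

Denote the cohomology of this complex in degree $s$ by $\Ob^s(X,A)$. Since $H^*(Y)$ is polynomial, its higher derived indecomposables vanish, and the composite functor spectral sequence of \cite[Section 2]{Mi} gives the second fact.

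\begin{itemize}
\item[(M)] There is a natural isomorphism, where $\Uu$ is the category of unstable modules over the Steenrod algebra,
\[\Ob^s(X,A)\cong\Ext^s_{\Uu}\big(\Sigma\FF_2\oplus\Sigma^3\FF_2,\ \Sigma^{s-2}H^*(X,A)\big).\]
\end{itemize}

Here $\Sigma\FF_2\oplus\Sigma^3\FF_2$ is the desuspension of the module of indecomposables of $H^*(Y)$. Let
\[U^{s,t}=\Ext^s_\Uu(\Sigma^3\FF_2,\Sigma^{s+t+3}\FF_2)\]
be the unstable Adams $E_2$-term of $S^3$ in filtration $s$ and stem $t$. The summand $\Sigma\FF_2$ gives the $E_2$-term of $S^1$, which is concentrated in stem $0$. Hence a single cell of dimension $2j\geq 6$ contributes $U^{s,2j-5}$ to $\Ob^s$. We only need the upper edge of these groups.

\begin{theorem}[Mahowald]\label{theo:edge}
Let $t$ be odd and positive.
\begin{enumerate}
\item $U^{s,t}=0$ for $t<2s-3$.
\item If $s\equiv 1,2\pmod 4$, then also $U^{s,2s-3}=0$.
\item If $s\equiv 1\pmod 4$, then $h_1:U^{s,2s-1}\to U^{s+1,2s}$ is injective.
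\end{enumerate}
\end{theorem}

This is read off from the known form of the $E_2$-term. Above a line of slope $1/5$, Mahowald \cite{Ma} identifies its positive stems with the Adams $E_2$-term of the mod $2$ Moore spectrum, shifted by one in stem and in filtration. The edge of the latter is given by Adams periodicity \cite{Ad}, and the remaining low stems are tabulated in \cite{CM}. The edge consists of the translates by multiples of $(t,s)=(8,4)$ of the six classes
\[\eta,\ \eta^2,\ \eta^3,\ \nu',\ \nu'\eta,\ \nu'\eta^2\quad\text{at}\quad(1,1),\ (2,2),\ (3,3),\ (3,2),\ (4,3),\ (5,4).\]

Define
\[m(s)=\begin{cases}s+3&\text{if }s\equiv 1\pmod 4,\\ s+2&\text{if }s\equiv 2\pmod 4,\\ s+1&\text{otherwise.}\end{cases}\]

\begin{lemma}\label{lemm:vanish}
Let $s\geq 4$.
\begin{enumerate}
\item We have $\Ob^s(P_q^j,P_q^2)=0$ for $2\leq j\leq s$. If $s\equiv 1,2\pmod 4$, this also holds for $j=s+1$.
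\item The restriction $\Ob^s(\CP^\infty,\CP^2)\to\Ob^s(\CP^{m(s)-1},\CP^2)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The cohomology of $P_q$ is even, so the skeleta give long exact sequences in $\Ext$. Part (1) follows from (M) and the first two parts of Theorem \ref{theo:edge}. It implies (2) unless $s\equiv 1\pmod 4$.

In that case let $j=s+2$ and take a class on $(\CP^\infty,\CP^2)$. By (1), its restriction to $(\CP^{j+1},\CP^2)$ comes from a class on $(\CP^{j+1},\CP^{j-1})$. Let $u\in U^{s,2s-1}$ be the restriction of the latter to the $2j$-cell. Since $j$ is odd, $Sq^2x^j=x^{j+1}$, and the connecting homomorphism for these two cells is multiplication by $h_1$. Thus $h_1u=0$, and $u=0$ by part (3) of Theorem \ref{theo:edge}. So the class vanishes on $(\CP^j,\CP^2)$.
\end{proof}

\begin{lemma}\label{lemm:step}
Consider an $(s-1)$-stage on $(P_q,P_q^r)$, with $q\geq 1$ and obstruction $o$. Its pullback along $f_q$ lifts to an $s$-stage in each of the following situations:
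\begin{enumerate}
\item $r\geq q-1$.
\item $r<q-1$, the stage is reduced, $s\geq 3$, and the class of $o$ restricts to zero in $\Ob^s(P_q^{q-1},P_q^r)$. Here we first allow a change of the stage as in {\rm(B)}.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first situation all components of $o$ lie in groups $H^{2j}$ with $j\geq q$, so $f_q^*o=0$ by Lemma \ref{lemm:cells}. In the second, the restriction of $o$ to $P_q^{q-1}$ is a coboundary. Restriction to a skeleton is surjective on cohomology, and hence on the cochain complex of (B). We may therefore change $o$ by a coboundary so that it vanishes on $P_q^{q-1}$, and conclude as before.
\end{proof}

\subsection{The prime two}
We always work relative to the $4$-skeleton, so that the Chern classes are fixed exactly.

\begin{definition}
A pair $(c_1,c_2)\in\ZZ_2^2$ has \textit{depth $s$} if there is a map $\CP^2\to Y$ with these Chern classes which admits a reduced $(s-1)$-stage on $(\CP^\infty,\CP^2)$.
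\end{definition}

\begin{proposition}\label{prop:amplifytwo}
Let $(c_1,c_2)$ have depth $s\geq 4$ and let $m=m(s)$. Then:
\begin{enumerate}
\item The pair $(c_1,c_2)$ is $2$-realizable on $\CP^{m-1}$.
\item The pair $(2c_1,4c_2)$ has depth $s+m$.
\end{enumerate}
\end{proposition}

\begin{proof}
By part (2) of Lemma \ref{lemm:vanish}, the class of the obstruction vanishes on $(\CP^{m-1},\CP^2)$. By part (1) of the same lemma, $\Ob^{s'}(\CP^{m-1},\CP^2)=0$ for all $s'>s$. The only borderline case is $s\equiv 1\pmod 4$ and $s'=s+1$, where $m-1=s'+1$ and $s'\equiv 2\pmod 4$. Using (B) repeatedly, we obtain stages of every order on $(\CP^{m-1},\CP^2)$. Each correction changes only the last stage constructed, so they converge to a map $\CP^{m-1}\to Y$ extending the given map on $\CP^2$. This proves (1).

For (2), we construct a reduced $(s+i-1)$-stage on $(P_{m-i},P_{m-i}^2)$ for $0\leq i\leq m$. For $i=0$ we pull back the given stage along $g_m$. Its obstruction class vanishes on $P_m^{m-1}$ by naturality, so Lemma \ref{lemm:step} gives the case $i=1$. For $1\leq i<m$ we have
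\[m-i-1\leq s+2-i\leq s+i.\]
So either $m-i\leq 3$, or $\Ob^{s+i}(P_{m-i}^{m-i-1},P_{m-i}^2)=0$ by Lemma \ref{lemm:vanish}. In both cases Lemma \ref{lemm:step} gives the next step.

For $i=m$ we obtain a reduced $(s+m-1)$-stage on $(\CP^\infty,\CP^2)$. The map on $\CP^2$ is the original one precomposed with $g_0$, so its Chern classes are $(2c_1,4c_2)$.
\end{proof}

\begin{theorem}\label{theo:two}
A pair $(c_1,c_2)\in\ZZ_2^2$ with discriminant $D$ is $2$-realizable on $\CP^n$ for all $n<F_2(D)$, except possibly when $n=5$ and $D\equiv 20\pmod{32}$.
\end{theorem}

\begin{proof}
We may assume that $D$ is not a square and, by \eqref{eq:normal}, that the pair is $(2^ab_1,4^ab_2)$, where $b_1$ and $b_2$ are the trace and norm of $\omega$. Since $t_{\leq 4}Y=K(\ZZ_2,2)\times K(\ZZ_2,4)$, the pair $(b_1,b_2)$ is $2$-realizable on $\CP^2$.

\textit{The unramified case.} Here $F_2(D)=3\cdot 2^a$, so the case $a=0$ is done. The map $\CP^2\to Y_0$ extends over $\CP^\infty$, because $Y_0$ is a product of mod $2$ Eilenberg--MacLane spaces. Pull this $0$-stage back along $g_3$ and apply part (1) of Lemma \ref{lemm:step} to $f_3$, $f_2$ and $f_1$. We obtain a $3$-stage on $(\CP^\infty,\CP^2)$, which is reduced since $g_0$ is zero on reduced cohomology. So for $a=1$ the pair has depth $4$.

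Since $m(4)=5$, Proposition \ref{prop:amplifytwo} realizes this pair on $\CP^4$. The case $a=1$ is precisely the case $D\equiv 20\pmod{32}$, and $n=5$ is the stated exception. The same proposition gives depth $9$ for $a=2$. For $a\geq 2$, the number $s=3\cdot 2^a-3$ is congruent to $1$ modulo $4$, and
\[m(s)=3\cdot 2^a,\qquad s+m(s)=3\cdot 2^{a+1}-3.\]
By induction the pair has depth $3\cdot 2^a-3$, and it is $2$-realizable on $\CP^n$ for $n<3\cdot 2^a$.

\textit{The ramified case.} Here $F_2(D)=2^{a+2}$, and $b_1$ and $b_2$ are even because $\omega$ is a uniformizer. The only obstruction to realizing $(b_1,b_2)$ on $\CP^3$ is pulled back from $H^6(t_{\leq 4}Y)$, as $\pi_5Y=\ZZ/2$. It vanishes since both Chern classes are even. This settles the case $a=0$.

The resulting map $\CP^3\to Y$ is zero on reduced cohomology. So its projection to $Y_1$ factors through the fibre $\Omega K_1$ of $Y_1\to Y_0$, and therefore extends to a reduced $1$-stage on $(\CP^\infty,\CP^3)$. Pull it back along $g_4$ and apply part (1) of Lemma \ref{lemm:step} to $f_4,\dots,f_1$. We obtain a reduced $5$-stage, so for $a=1$ the pair has depth $6$. For $a\geq 1$, the number $s=2^{a+2}-2$ is congruent to $2$ modulo $4$, and
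\[m(s)=2^{a+2},\qquad s+m(s)=2^{a+3}-2.\]
By induction the pair has depth $2^{a+2}-2$, and it is $2$-realizable on $\CP^n$ for $n<2^{a+2}$.
\end{proof}

\section{Bundles over projective spaces}\label{sec:main}

\subsection{Complex projective spaces}
We now prove the main result.

\begin{theorem}\label{theo:main}
Let $n\geq 1$, let $c_1,c_2$ be integers and let $D=c_1^2-4c_2$. If $n=5$ and $D\equiv 20\pmod{32}$, no rank two bundle over $\CP^n$ has Chern classes $c_1x$ and $c_2x^2$. In all other cases the following are equivalent:
\begin{enumerate}
\item There is a topological rank two bundle over $\CP^n$ with these Chern classes.
\item The conditions $(S_n)$ hold.
\item $n<F_\ell(D)$ for every prime $\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{prop:five}. The class of a bundle as in (1) is $(1+y)^\alpha+(1+y)^\beta$ in $K(\CP^n)=\ZZ[y]/(y^{n+1})$, so (1) implies (2). By Proposition \ref{prop:necessary}, (2) implies (3).

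Assume (3). For odd $\ell$, the pair $(c_1,c_2)$ is a twist of $(0,-D/4)$, so it is $\ell$-realizable on $\CP^n$ by Theorem \ref{theo:odd}. It is $2$-realizable by Theorem \ref{theo:two}. Lemma \ref{lemm:square} now gives (1).
\end{proof}

\subsection{Quaternionic projective spaces}

\begin{theorem}\label{theo:quat}
Let $k$ be an integer satisfying $(C_1),\dots,(C_n)$. Then $k$ is $\ell$-realizable on $\HP^n$ for every odd prime $\ell$. If $k$ is odd, it is the degree of a self-map of $\HP^n$.
\end{theorem}

\begin{proof}
The congruences imply that $a_m(k)$ is an integer for $m\leq n$. By Lemma \ref{lemm:am}, we have $2n<F_\ell(4k)$ for all $\ell$. Theorem \ref{theo:odd} gives the first claim.

The second claim is clear for $n=1$. If $n\geq 2$ and $k$ is odd, then $(C_2)$ gives $k\equiv 1\pmod 8$, so $k=t^2$ with $t\in\ZZ_2^\times$. Sullivan's Galois action \cite{Su} provides a self-map of $BSU(2)^\wedge_2$ of degree $t^2$ for every such $t$. We conclude by Lemma \ref{lemm:square}.
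\end{proof}

\subsection{Examples}

\begin{example}
For $(c_1,c_2)=(0,36)$ we have $D=-144$. Then $F_2=8$, $F_3=12$, $F_5=\infty$ and $F_7=8$, while $F_\ell\geq 12$ for larger primes. So these Chern classes are realized on $\CP^7$ and not on $\CP^8$.
\end{example}

\begin{example}
Let $N=\mathrm{lcm}(1,\dots,n)$, and let $c_1=0$ and $c_2$ be any multiple of $N^2$. At each prime where $D$ is not a square we have $a\geq v(N)$, so that $F_\ell(D)\geq\ell^{v(N)+1}>n$. The exceptional case does not occur, since $16$ divides $c_2$ when $n=5$. Hence every multiple of $N^2$, of either sign, is the second Chern class of an $SU(2)$-bundle over $\CP^n$.
\end{example}

\begin{example}
The integer $k=5049=3^3\cdot 11\cdot 17$ is congruent to $1$ modulo $8$ and is a square in $\QQ_5$ and in $\QQ_7$. For $D=4k$ we have $F_3=18$, $F_{11}=22$ and $F_{13}=14$, while $F_\ell\geq 18$ for larger primes. By Theorem \ref{theo:odd} and the argument of Theorem \ref{theo:quat}, it is the degree of a self-map of $\HP^6$. It is not the degree of a self-map of $\HP^7$, since $(C_7)$ fails at the prime $13$.
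\end{example}

\end{document}
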